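\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}

\title{The solvable cases of the Lorenz system and the algebraic independence of its solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for all real parameters $a\neq0$, $b$, $c$, when the Lorenz system can be solved by means of equations of lower order. Quadratures, linear equations of any order and abelian functions are admitted freely. The general solution can then be obtained from first-order algebraic differential equations if and only if $(a,b,c)=(\frac12,1,0)$. It can be obtained from second-order equations if and only if the parameters lie in one of the six families of Segur and Ku\'s. Outside these families we find every particular solution that can be so obtained. All other solutions have transcendence degree $0$ or $3$ over every differential field. Any number of them, distinct up to the symmetry of the system, are algebraically independent. This applies to the chaotic values $(10,\frac83,28)$, where the only exceptions are the steady states and the solutions on the $z$-axis.
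\end{abstract}

\bigskip
\noindent{\bf Keywords:} Lorenz system; Painlev\'e test; invariant algebraic curve; irreducibility; strong minimality; algebraic independence
\bigskip

\section{Introduction}\label{sec1}

Haken \cite{Haken} observed that the Maxwell--Bloch equations of a resonant single-mode laser coincide, after rescaling, with the convection model of Lorenz \cite{Lorenz},
\begin{equation}\label{L}
\left\{
\begin{array}{rcl}
x'&=&a(y-x),\\
y'&=&cx-y-xz,\\
z'&=&xy-bz.
\end{array}\right.
\end{equation}
For the laser, $a$ and $b$ are ratios of decay rates and $c$ measures the pumping, so the physical range is $a>0$, $b>0$, $c>1$. We allow all real $a\neq0$, $b$, $c$, and complex-valued solutions $s=(x,y,z)$. The vector field of (\ref{L}) is denoted by $X$. It commutes with the symmetry $\sigma(x,y,z)=(-x,-y,z)$.

Bougoffa, Al-Awfi and Bougouffa \cite{BAB} turned (\ref{L}) into one third-order equation. For $b=2a$ they reduced it to equations of Abel, Duffing, Emden--Fowler and Painlev\'e type. They also obtained two relations valid for all parameters, but these contain quadratures of the unknown $z$ and give first integrals only in particular cases. A polynomial $f$ with $Xf=\lambda f$, and hence a first integral $fe^{-\lambda t}$, exists in the following cases, which group together the six families of Segur \cite{Segur} and Ku\'s \cite{Kus}:
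\begin{itemize}
\item[(S1)] $b=2a$, with $\lambda=-2a$ and $f=x^2-2az$;
\item[(S2)] $b=1$ and $c(a-1)=0$, with $\lambda=-2$ and $f=y^2+z^2-cx^2$;
\item[(S3)] $b=6a-2$ and $(a-1)(3a-1)(c-2a+1)=0$, with $\lambda=-4a$ and
\begin{align*}
f={}&x^4-4ax^2z-4a^2y^2+4(2a-1)(2axy-cx^2)\\
&+8a(3a-1)(c-2a+1)z.
\end{align*}
\end{itemize}
We call these triples $(a,b,c)$ \emph{special}. Llibre and Zhang \cite{LZ} and Swinnerton-Dyer \cite{SD} classified the Darboux polynomials of $X$, that is, the nonconstant polynomials $f$ which divide $Xf$. We use their result in the following form.
\begin{itemize}
\item[(D)] If $(a,b,c)$ is not special, there is no Darboux polynomial. If it is special and different from $(\frac12,1,0)$, there are only finitely many irreducible ones, up to constant factors.
\end{itemize}
Passing from $f$ to $f\bar f$ shows that (D) is the same statement for real and for complex coefficients.

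The Painlev\'e test for (\ref{L}) was carried out in \cite{Segur,TW}. Besides $b=2a$ it singles out the line $b=1-3a$, on which a further first integral has been conjectured; see \cite{YC}. Elliptic and trigonometric solutions were studied in \cite{Kud}. A complete set of meromorphic first integrals was excluded in \cite{HSL} under an arithmetic condition on the parameters. These results do not decide whether reductions like those of \cite{BAB} exist for other parameters or for individual orbits.

To make this question precise, let a \emph{differential field} be a field containing $\C$, with a derivation that vanishes on $\C$. For $\ell=1,2$, such a field $K$ has \emph{level $\ell$} if there is a tower of differential fields $\C=K_0\subset\dots\subset K_n=K$ in which each step is of one of two kinds:
\begin{itemize}
\item[(A)] $K_j$ has transcendence degree at most $\ell$ over $K_{j-1}$;
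\item[(B)] $K_j=K_{j-1}(g)$, where $g$ is a point of a connected complex algebraic group $G$ with $g'g^{-1}\in\mathrm{Lie}(G)\otimes K_{j-1}$.
\end{itemize}
A solution is \emph{$\ell$-solvable} if its coordinates lie in a field of level $\ell$. Step (B) covers quadratures, linear equations of any order, and substitution into elliptic or abelian functions. Thus level 1 includes all classical functions in the sense of Umemura \cite{Um}, as well as solutions of Riccati and Abel equations. Level 2 adds all second-order algebraic equations, such as those of Duffing and Painlev\'e, with any previously constructed function as independent variable.

For a solution $s$ in a differential extension of $K$, we write $d(s/K)$ for the transcendence degree of $K(s)$ over $K$. We call $s$ \emph{dense} if $d(s/\C)=3$.

Questions of this type have been answered for the Painlev\'e equations \cite{Nis,Um,UW,NP} and for certain Li\'enard and Lotka--Volterra systems \cite{FJMN,DN}. The closest work is that of Jaoui \cite{J2}. He proves the alternative $d(s/K)\in\{0,n\}$ for polynomial vector fields on $\C^n$ of degree at least two with generic coefficients, a class which does not contain (\ref{L}). He also gives a criterion for this alternative which requires an equilibrium lying on no proper invariant subvariety of positive dimension. To our knowledge, neither the invariant algebraic curves of (\ref{L}) nor the algebraic relations among its solutions have been determined before.

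We will show that the general solution of (\ref{L}) is 1-solvable only at $(\frac12,1,0)$ and 2-solvable only at the special triples. For all other triples we list the 2-solvable solutions (Theorem \ref{main}) and prove that the remaining ones are algebraically independent up to $\sigma$ (Theorem \ref{indep}). The main idea is that, when the Painlev\'e test fails, the Laurent solutions have too few free coefficients to represent a dense solution.

\section{Reduction of the Lorenz system to an anharmonic oscillator}\label{sec2}

The first equation of (\ref{L}) gives $y=x+x'/a$, and the second becomes
\begin{equation}\label{xeq}
x''+\mu x'+\nu x+axz=0,\qquad \mu=a+1,\quad \nu=a(1-c).
\end{equation}
Put $x=2iu$, $Z=(x^2-2az)/4$ and $\gamma=2a-b$. Then (\ref{L}) is equivalent to
\begin{equation}\label{osc}
u''+\mu u'+\nu u=2u^3+2uZ,\qquad Z'+bZ=\gamma u^2 .
\end{equation}
In terms of $W=Z+u^2=-az/2$, this reads
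\begin{equation}\label{oscW}
u''+\mu u'+\nu u=2uW,\qquad W'+bW=(u^2)'+2au^2 .
\end{equation}

We need all solutions in a field $k((\tau^{1/m}))$ with derivation $d/d\tau$, where $k\supset\C$ is any field. The compatibility conditions below are those of \cite{Segur,TW}. We derive them because the coefficients are used later.

Suppose that $\ord u\geq0$, where $u=0$ is allowed. The right side of the second equation in (\ref{oscW}) has order greater than $-1$, so $\ord W\geq0$. The first equation then gives $\ord(u'+\mu u)'\geq0$, so $\ord u'\geq0$. Hence $s$ has no pole. If $j$ were the least non-integer exponent in $s$, the exponent $j-1$ would occur on the left of (\ref{L}) and not on the right. Thus $s\in k[[\tau]]^3$.

Suppose that $\rho=\ord u<0$. The first equation in (\ref{oscW}) gives $2W=\rho(\rho-1)\tau^{-2}+\cdots$. The second then gives $\rho=-1$ and $u^2=\tau^{-2}+\cdots$. After applying $\sigma$ if necessary,
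\[
u=\tau^{-1}+\sum_{j>0}u_j\tau^{j-1},\qquad Z=\sum_{j>0}Z_j\tau^{j-2}.
\]
The coefficients of $\tau^{j-3}$ in (\ref{osc}) express
\begin{equation}\label{rec}
(j-2)Z_j\qquad\text{and}\qquad (j+1)(j-4)u_j-2Z_j
\end{equation}
as polynomials over $\C$ in the coefficients of smaller index. If $j$ were the least non-integer with $(u_j,Z_j)\neq0$, both polynomials would vanish, which is impossible. So only integers occur, and we write
\begin{equation}\label{laurent}
u=\tau^{-1}+p+q\tau+r\tau^2+\beta\tau^3+\cdots .
\end{equation}
The indices $j=1,2,3$ give
\begin{align}
&Z_1=-\gamma,\qquad 6p=2\gamma-\mu,\label{j1}\\
&\gamma(2p+b)=0,\qquad 2Z_2=\nu-6q-6p^2+2\gamma p,\label{j2}\\
&Z_3=(3b+2\gamma)q-\tfrac12b\nu+(3b+\gamma)p^2-\gamma bp,\label{j3a}\\
&4r=-6(2p+b)q+b\nu+4p^3-(4\gamma+6b)p^2+2\gamma bp.\label{j3b}
\end{align}
The index $j=4$ determines $Z_4$, leaves $\beta$ free, and requires
\begin{equation}\label{j4}
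Q:=4(6p-\gamma)r+4\gamma pq+(2p-b)Z_3=0 .
\end{equation}
Since $3(2p+b)=3a+b-1$, Eq.~(\ref{j2}) leaves two cases.

\subsection{Case 1: $b=2a$}
Here $\gamma=0$, $p=-(a+1)/6$ and
\[
Q=-2(a-1)(2a-1)q+b\nu\left(5p+\tfrac b2\right)+24p^4-30bp^3-3b^2p^2 .
\]
For $a=1$ this equals $\frac4{27}(9c-1)$, and for $a=\frac12$ it equals $\frac38c$.

\subsection{Case 2: $b=1-3a$}
Here $p=-b/2$ and
\begin{equation}\label{case2}
4r=ab(1-c-4b),\qquad Q=ab\,[\,b(5-7a)-(1-a)(1-c)-12q\,].
\end{equation}

\medskip
Consequently, the equation $Q=0$ has at most one root $q$, unless $(a,b,c)$ belongs to
\[
\Pi=\{(\tfrac12,1,0),\ (1,2,\tfrac19)\}\cup\{(\tfrac13,0,c):c\in\mathbb R\}.
\]
All triples in $\Pi$ are special. The expressions (\ref{rec}) determine $u_j$ and $Z_j$ for $j\geq5$, so we have proved the following.

\begin{lemma}\label{formal}
Every solution in $k((\tau^{1/m}))$ lies in $k((\tau))$. If it has a pole, then $b=2a$ or $b=1-3a$, and $\pm u$ has the form (\ref{laurent}). If in addition $(a,b,c)\notin\Pi$, then $p,q,r$ are complex numbers determined by $a,b,c$, and all coefficients of $s$ lie in $\C[\beta]$.
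\end{lemma}

\section{Poles of the solutions of the Lorenz system}\label{sec3}

We now transfer Lemma \ref{formal} to abstract fields. Valuations and Puiseux series were used for related purposes by Nishioka \cite{Nis} and Demina \cite{Dem}.

Let $F$ be a differential field which is finitely generated as a field over $\C$. A \emph{divisor} of $F$ is the discrete valuation $v$ attached to an irreducible hypersurface in a normal variety with function field $F$. Let $\cO$ be its ring, $\pi$ a uniformizer and $\widehat F$ the completion. Since $\cO$ is a localization of a finitely generated algebra, each $\C$-derivation $\partial$ of $F$ satisfies $v(\partial f)\geq v(f)-\mathrm{const}$. It therefore extends continuously to $\widehat F$ and to every finite extension of $\widehat F$.

We call $v$ \emph{fixed} if $v(f')\geq v(f)$ for all $f\in F$. We call it \emph{movable} if some finite extension of $\widehat F$ is a field $k((\tau^{1/m}))$ with derivation $d/d\tau$. A sufficient condition for $v$ to be movable is
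\begin{equation}\label{mov}
v(\pi')\leq0\qquad\text{and}\qquad v(f')\geq v(\pi')\ \text{ for all } f\in\cO .
\end{equation}
Indeed, the derivation $\Delta f=f'/\pi'$ then preserves $\widehat\cO$, and $\Delta\pi=1$. Its kernel $k$ in $\widehat\cO$ is a field, because $\Delta$ lowers every positive valuation by exactly one. For $f\in\widehat\cO$, the sum $\sum_n(-\pi)^n\Delta^nf/n!$ lies in $k$ and is congruent to $f$ modulo $\pi$. Hence $\widehat F=k((\pi))$ and $\Delta=d/d\pi$. The series $\tau=\int d\pi/\pi'$, taken without constant term, has valuation $m=1-v(\pi')\geq1$ and satisfies $\tau'=1$. Adjoining to $k$ an $m$-th root of its leading coefficient gives the required field. When $v(\pi')=0$ we simply have $\widehat F=k((\tau))$.

Suppose in particular that $F$ has transcendence degree one over a differential subfield $K$. Each place $v$ of $F/K$ is a divisor. Its completion is $K_v((\pi))$, where $K_v$ is finite over $K$ and hence stable under the derivation. If $v(\pi')\geq1$, then $v$ is fixed, and otherwise (\ref{mov}) holds. Thus \emph{every place of $F/K$ is fixed or movable}.

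Now let $s\in F^3$ be a solution with $x\neq0$ which has a pole at a divisor $v$.

\subsection{Case 1: $v$ is fixed}
Eq.~(\ref{xeq}) gives $v(z)\geq0$. From $xy=z'+bz$ we get $v(xy)\geq0$, and from $y=x+x'/a$ we get $v(y)\geq v(x)$. As $s$ has a pole, it follows that $v(x)<0<v(y)$. With $\xi=1/x$ the system becomes
\begin{equation}\label{slow}
\xi'=a\xi-a\xi^2y,\qquad y=\xi(z'+bz),\qquad z=c-\xi(y'+y).
\end{equation}
Let $R_n=\C[\xi]+\xi^n\cO$. If $y,z\in R_n$, then the ring $R_n$ is stable under the derivation, and (\ref{slow}) gives $y,z\in R_{n+1}$. Starting from $n=0$, we obtain $y,z\in\C[[\xi]]$. Hence $\partial s=(ds/d\xi)\,\partial\xi$ for every $\C$-derivation $\partial$ of $F$.

\subsection{Case 2: $v$ is movable and $(a,b,c)\notin\Pi$}
By Lemma \ref{formal}, $s$ is a Laurent series in $\tau$ whose coefficients are complex polynomials in $\beta$. By continuity, every $\C$-derivation $\partial$ of $F$ may be applied term by term. Hence
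\[
\partial s=s_\tau\,\partial\tau+s_\beta\,\partial\beta ,
\]
where the termwise partial derivatives $s_\tau$ and $s_\beta$ do not depend on $\partial$.

\medskip
In both cases the vectors $\partial s$ span a space of dimension at most two. If $s$ were dense, the derivations $\partial/\partial x$, $\partial/\partial y$, $\partial/\partial z$ of $\C(s)$ would extend to $F$ and give three independent vectors. This proves the next lemma.

\begin{lemma}\label{poles}
Let $s\in F^3$ be a solution with $x\neq0$ and with a pole at $v$.
\begin{enumerate}
\item If $v$ is fixed, then $x$ has a pole, $y$ and $z-c$ are power series in $1/x$ over $\C$ without constant term, and $s$ is not dense.
\item If $v$ is movable and $(a,b,c)\notin\Pi$, then $s$ is not dense.
\end{enumerate}
\end{lemma}

\section{Solutions of the Lorenz system when $d(s/\C)\leq1$}\label{sec4}

In this section $b\neq2a$, $(a,b)\neq(\frac13,0)$, and $s$ is a holomorphic solution with $d(s/\C)\leq1$. If $x=0$, then $y=0$ and $z=Ce^{-bt}$. The steady states with $x\neq0$ are
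\[
s_\pm=\left(\pm\sqrt{b(c-1)},\ \pm\sqrt{b(c-1)},\ c-1\right),
\]
and the Jacobian matrix at these points has the characteristic polynomial
\begin{equation}\label{char}
\lambda^3+(a+b+1)\lambda^2+b(a+c)\lambda+2ab(c-1).
\end{equation}

Assume from now on that $x\neq0$ and that $s$ is not constant. Let $\Gamma$ be the compact Riemann surface of $F=\C(s)$. The derivation is a nonzero meromorphic vector field on $\Gamma$, and the fixed places are its zeros. At a movable place $F\subset\C((\tau))$ by Lemma \ref{formal}, so $\tau$ is a local coordinate. The vector field is therefore holomorphic on all of $\Gamma$. At a zero of it, $s$ either takes a steady-state value or has a pole. In the latter event $1/x$ is a local coordinate by Lemma \ref{poles}, and the zero is simple by (\ref{slow}).

Let $N$ be the number of movable poles of $s$. If $N=0$, then $y$ has no pole and vanishes at the poles of $s$, so $y=0$. This forces $z=c$, $bc=0$ and $x=Ce^{-at}$.

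Let $N\geq1$. Then $b=1-3a\neq0$ by Lemma \ref{formal}. By (\ref{j1}) and (\ref{case2}), at every movable pole we have
\begin{equation}\label{res}
\begin{aligned}
\Res z\,dt&=4, & \Res x'^2dt&=4ab(1-c-4b),\\
\Res x^2dt&=4b, & \Res y^2dt&=\frac{4b}{a}(1-c-4b+a).
\end{aligned}
\end{equation}
We apply the residue theorem to these forms, as Hone \cite{Hone} did to exclude elliptic travelling waves. Since $\Gamma$ carries a holomorphic vector field, its genus is $0$ or $1$. In genus one there are no fixed places, and the residues of $z\,dt$ would add up to $4N\neq0$. So $\Gamma$ is a sphere, and the vector field has one double zero or two simple zeros.

With two simple zeros, the field is $\kappa\zeta\,d/d\zeta$ in a suitable coordinate $\zeta=e^{\kappa(t-t_0)}$. For $f\in\C[x,y,z]$ finite at $\zeta=0$ and $\zeta=\infty$, the residue theorem then says
\begin{equation}\label{sum}
\sum_{\text{movable poles}}\Res f\,dt=\frac{f|_{\zeta=\infty}-f|_{\zeta=0}}{\kappa}.
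\end{equation}

\subsection{Case 1: one double zero}
Now $s$ is rational in $t$ and finite at infinity, so $s=s_*+s_1/t+\cdots$ with $s_*$ a steady state. By (\ref{res}), the coefficient of $1/t$ in $x^2$ is $2x_*x_1=4bN\neq0$. Thus $x_*\neq0$ and $s_1\neq0$. Since $s'=O(t^{-2})$, the vector $s_1$ lies in the kernel of the Jacobian matrix at $s_*$. But the constant term of (\ref{char}) is $2ax_*^2\neq0$. This case does not occur.

\subsection{Case 2: two simple zeros, neither a pole of $s$}
Taking $f=x'^2$ in (\ref{sum}) gives $c=1-4b=12a-3$. Taking $f=x^2$ shows that $x^2$ has different values at the two zeros, so $s$ vanishes at one of them.

For these parameters, $u_*=b/(e^{b\tau}-1)$ satisfies $u_*'+bu_*+u_*^2=0$ and solves (\ref{osc}) with $Z=-\gamma u_*$. By Lemma \ref{formal}, $\pm u=u_*+O(\tau^3)$ at every pole. There one factor of
\[
(u'+bu+u^2)(u'+bu-u^2)
\]
is $O(\tau^2)$ and the other is $O(\tau^{-2})$. The product thus has no pole on $\Gamma$. It vanishes where $s=0$, so it vanishes identically. Hence $u=\pm b/(e^{b(t-t_0)}-1)$.

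\subsection{Case 3: two simple zeros, with a pole of $s$ at $\zeta=\infty$}
By (\ref{slow}), $\kappa=-a$. A pole at $\zeta=0$ would give $\kappa=a$, so $s$ takes a steady-state value $s_*$ there. The rational function $x(\zeta)$ has degree $N+1$. At $\zeta=\infty$ we have $y=0$ and $z=c$. Taking $f=z$ and $f=y^2$ in (\ref{sum}), we obtain
\begin{equation}\label{two}
4Na=z_*-c,\qquad 4Nb(1-c-4b+a)=y_*^2 .
\end{equation}

\subsubsection{Eq.~(\ref{two}) with $s_*=0$}
Here $c=-4Na$ and $1-c=4-13a$, so $a=3/(13+4N)$. Let $m$ be the order of $x$ at $\zeta=0$, so that $1\leq m\leq N+1$. By (\ref{xeq}), $-ma$ is a root of $\lambda^2+\mu\lambda+\nu$. This means $a(m^2-m-13)=m-4$, or
\[
(m-4)(3m-4-4N)=3 .
\]
The integer solutions are $(m,N)=(1,0),(3,2),(5,2),(7,4)$. Only $(3,2)$ satisfies both $N\geq1$ and $m\leq N+1$. Hence $(a,b,c)=(\frac17,\frac47,-\frac87)$ and
\[
x=\frac{C\zeta^3}{(\zeta-\zeta_1)(\zeta-\zeta_2)} .
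\]
The vanishing of $x'+ax=ay$ at infinity gives $\zeta_1+\zeta_2=0$, and (\ref{laurent}) fixes $C$ up to sign. After rescaling $\zeta$,
\[
u=\frac{2a\zeta^3}{1-\zeta^2},\qquad Z=\frac{4a^2\zeta^4}{1-\zeta^2}.
\]
Substitution shows that this pair solves (\ref{osc}).

\subsubsection{Eq.~(\ref{two}) with $s_*=s_\pm$}
Put $n=4N$. Eq.~(\ref{two}) gives
\[
a=-\frac1n,\qquad b=\frac{n+3}{n},\qquad 1-c=\frac{4n+13}{n+1}.
\]
Let $m$ be the least order at $\zeta=0$ of the coordinates of $s-s_*$. Then $1\leq m\leq N+1$, so $n\geq4m-4$. Moreover $-ma=m/n$ is a root of (\ref{char}), that is,
\begin{equation}\label{dio}
(n+1)m^2(m+2n+2)=(n+3)\left[(3m-8)n^2+13(m-2)n+m\right].
\end{equation}
For $m=1,2$ the right side is negative. For $m=3$ it exceeds the left side by $n^3-2n^2-21n-36$, which is positive since $n\geq8$. For $m\geq4$ we have $n\geq3m$, and the bracket exceeds $mn^2\geq3m^2n\geq m^2(m+2n+2)$. So (\ref{dio}) is impossible.

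\medskip
Collecting the cases, we obtain the following list. Explicit trigonometric solutions have been found before \cite{Kud}; what we claim is that the list is complete.

\begin{proposition}\label{curves}
Let $b\neq2a$ and $(a,b)\neq(\frac13,0)$. The solutions with $d(s/\C)\leq1$ are exactly:
\begin{enumerate}
\item the steady states $s_\pm$;
\item $x=y=0$, $z=Ce^{-bt}$;
\item $x=Ce^{-at}$, $y=0$, $z=c$, when $bc=0$;
\item $x=\pm2ib/(e^{b(t-t_0)}-1)$, when $b=1-3a$ and $c=12a-3$;
\item $x=\frac{4i}{7}\zeta^3/(1-\zeta^2)$ with $\zeta=e^{-(t-t_0)/7}$, when $(a,b,c)=(\frac17,\frac47,-\frac87)$.
\end{enumerate}
Here $C,t_0\in\C$. In the last two items $y=x+x'/a$, and $z$ is given by (\ref{xeq}).
\end{proposition}

\section{Solutions of the Lorenz system when $d(s/K)=2$ or $1$}\label{sec5}

Now $K$ is an arbitrary differential field, possibly with constants outside $\C$. For $P\in K[x,y,z]$, let $P^\delta$ be obtained by differentiating the coefficients. The ideal of all $P$ with $P(s)=0$ is stable under $P\mapsto P^\delta+XP$. We assign the weights $\wt x=1$ and $\wt y=\wt z=2$, so that $X$ raises the weight by at most one.

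\subsection{Case 1: $d(s/K)=2$}
The ideal of $s$ is principal, so there is a polynomial $P\notin K$ with
\begin{equation}\label{darb}
P^\delta+XP=\Lambda P,\qquad \Lambda\in K[x,y,z].
\end{equation}
Consider any such $P$. Comparing weights gives $\Lambda=\lambda_0+\lambda_1x$ with $\lambda_0,\lambda_1\in K$. Hence $S=P\cdot(P\circ\sigma)$ satisfies $S^\delta+XS=2\lambda_0S$. Write $S=\sum k_if_i$, with $f_i\in\C[x,y,z]$ and with $k_i\in K$ linearly independent over $\C$. Then
\[
\sum k_i\,Xf_i=\sum(2\lambda_0k_i-k_i')f_i .
\]
Extend the $k_i$ to a $\C$-basis of $K$ and compare coefficients. This shows that the complex span of $1$ and the $f_i$ is stable under $X$. Its elements that vanish at the origin form a nonzero subspace. This subspace is also stable, because $X$ vanishes at the origin. An eigenvector of $X$ in it is a Darboux polynomial. By (D), we conclude:

\begin{lemma}\label{surf}
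If $(a,b,c)$ is not special, then (\ref{darb}) has no solution $P\notin K$. In particular, $d(s/K)\neq2$ for every solution $s$.
\end{lemma}

\subsection{Case 2: $d(s/K)=1$ and $s$ is dense}
We may assume that $K$ is finitely generated as a field over $\C$. To see this, let $K_0$ be generated by the coefficients of a reduced Gr\"obner basis of the ideal of $s$. For a basis element $P$, the polynomial $P^\delta$ is in normal form, so it equals minus the normal form of $XP$. Its coefficients therefore lie in $K_0$. Thus $K_0$ is a differential field, and $d(s/K_0)=1$. We may also assume that $K$ is algebraically closed in $F=K(s)$.

The solution $s$ has a pole at some place of $F/K$. By Lemma \ref{poles}, all its poles are movable and $(a,b,c)\in\Pi$. We now exclude the triples of $\Pi$ other than $(\frac12,1,0)$. They lead to the second and third Painlev\'e equations \cite{Segur}, whose irreducibility is known \cite{UW}, but a direct argument is short.

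If $f\in\C[x,y,z]$ satisfies $Xf=\lambda f$ with $\lambda\in\C$, then $f(s)$ has no movable pole, since $d/d\tau$ increases the order of a pole. Hence $f(s)\in K$. Also, (\ref{laurent}) gives
\begin{equation}\label{ricc}
u'+u^2-2pu=3q-p^2+4r\tau+O(\tau^2).
\end{equation}
Below, $du$ is the differential of $F$ relative to $K$. By the residue theorem for $F/K$, the traces to $K$ of the residues of any differential add up to zero.

\subsubsection{$(a,b,c)=(1,2,\frac19)$}
Here $Z'=-2Z$, so $Z\in K$, and $Z\neq0$ by density. From (\ref{j1})--(\ref{j3b}) we get $p=-\frac13$, $Z_2=\frac19-3q$, $Z_3=-2Z_2$ and $4r=\frac83Z_2$. By (\ref{ricc}), at every pole
\[
u'=\mp(u^2+Z)-\frac23u+\frac{2Z}{3u}+O(u^{-2}).
\]
So $u'\,du$ has residue $\frac23Z\,v(u)$, with $v(u)<0$, at each pole $v$ of $s$. It is regular at all other places. This contradicts the residue theorem.

\subsubsection{$(a,b)=(\frac13,0)$}
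By (\ref{osc}), the polynomial
\[
I=u'^2+\tfrac43uu'-u^4-2u^2Z+\nu u^2
\]
satisfies $I'=-\frac43I$. So $I\in K$, and $I\neq0$ by density. Put $w=u'+\frac23u$ and $\omega=w\,du/u^2$.

At a zero of $u$ the solution is regular and $w^2=I+O(u^2)$. Hence $w=w_0+O(u^2)$ with $w_0\in K_v$ and $w_0^2=I$, and $\omega$ has zero residue. At a pole we have $p=r=0$, so (\ref{ricc}) gives
\[
\frac{w}{u^2}=\mp1+\frac{2}{3u}+O(u^{-2}),
\]
and $\omega$ has residue $\frac23v(u)<0$. Elsewhere $\omega$ is regular. This again contradicts the residue theorem.

\medskip
We have thus proved:

\begin{proposition}\label{one}
If $(a,b,c)\neq(\frac12,1,0)$ and $s$ is dense, then $d(s/K)\neq1$ for every differential field $K$.
\end{proposition}

\section{Integrability of the Lorenz system}\label{sec6}

We first pass from transcendence degrees to solvability. The argument is a standard one; compare \cite{Um,NP}. Let $\mathbf s$ be a finite family of solutions, and let $d(\mathbf s/K)$ be the transcendence degree of all their coordinates over $K$.

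In a step of type (A), this number drops by at most $\ell$. For a step of type (B), take a generic point $h$ of $G$ over $K_j(\mathbf s)$, and extend the derivation by $h'h^{-1}=g'g^{-1}$. Adjoining $h$ changes neither $d(\mathbf s/K_{j-1})$ nor $d(\mathbf s/K_j)$. The point $h^{-1}g$ has constant coordinates, which generate $K_j(h)$ over $K_{j-1}(h)$. Adjoining them one at a time gives a chain of differential fields along which $d$ drops by at most one at each step. Therefore:
\begin{itemize}
\item[($*$)] If $K$ has level $\ell$, one can descend from $d(\mathbf s/\C)$ to $d(\mathbf s/K)$ in steps of size at most $\ell$, through numbers of the form $d(\mathbf s/M)$ with $M$ a differential field.
\end{itemize}

Suppose that $(a,b,c)$ is special. Every solution satisfies $f(s)=Ce^{\lambda t}$, with $f$ as in (S1)--(S3). So $d(s/\C(e^{\lambda t}))\leq2$, and $s$ is 2-solvable. At $(\frac12,1,0)$ we have both $x^2-z=C_1e^{-t}$ and $y^2+z^2=C_2e^{-2t}$. Then $d(s/\C(e^t))\leq1$, and $s$ is 1-solvable. At any other special triple, a dense solution is not 1-solvable, because ($*$) would give a field $M$ with $d(s/M)=1$, contrary to Proposition \ref{one}.

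Dense solutions do exist at these other special triples. A nonconstant rational first integral $P_1/P_2$ in lowest terms would give infinitely many pairwise coprime Darboux polynomials $P_1-\lambda P_2$, contrary to (D). So the constants of $X$ in $\C(x,y,z)$ are the complex numbers. Hence the Wronskian $\det(X^if_j)$ of the monomials $f_j$ of degree at most $n$ is a nonzero polynomial, for every $n$. A solution is dense whenever none of these polynomials vanishes at its initial value.

Suppose that $(a,b,c)$ is not special. Proposition \ref{curves} applies, and the solutions listed there are elementary. Any other solution is dense, by Lemma \ref{surf} with $K=\C$. It then has $d(s/K)\in\{0,3\}$ for every $K$, by Lemma \ref{surf} and Proposition \ref{one}. By ($*$), $d(s/K)=3$ whenever $K$ has level 2. We arrive at the following classification.

\begin{theorem}\label{main}
Let $a\neq0$, $b$, $c$ be real.
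\begin{enumerate}
\item If $(a,b,c)=(\frac12,1,0)$, every solution of (\ref{L}) is 1-solvable.
\item At any other special triple, every solution is 2-solvable and no dense solution is 1-solvable. All initial values outside a countable union of algebraic surfaces give dense solutions.
\item If $(a,b,c)$ is not special, the 2-solvable solutions are exactly those listed in Proposition \ref{curves}. Every other solution is dense and satisfies $d(s/K)\in\{0,3\}$ for every differential field $K$.
\end{enumerate}
\end{theorem}

The solvability assertions in items 1 and 2 are classical \cite{Segur,Kus}; the new content is that no further reduction is possible. In the language of model theory, item 3 says that (\ref{L}) is strongly minimal once the listed curves are removed. For triples having a steady state that lies on none of these curves, the alternative $d(s/K)\in\{0,3\}$ could also be deduced from (D), Proposition \ref{curves} and the criterion of \cite{J2}.

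\section{Algebraic independence of the solutions of the Lorenz system}\label{sec7}

Let $s_1,\dots,s_n$ be dense solutions on a common disc, where $s_j=(x_j,y_j,z_j)$ solves (\ref{L}) with a non-special triple $(a_j,b_j,c_j)$. Assume that their $3n$ coordinates are algebraically independent over $\C$. Let $R=\C[s_1,\dots,s_n]$, and let $E$ be its field of fractions.

Let $s=(x,y,z)$ be a further dense solution, with a non-special triple $(a,b,c)$, and suppose that $d(s/E)<3$. By Theorem \ref{main}, $F=E(s)$ is a finite extension of $E$. We show that $x=\pm x_j$ for some $j$. As in \cite{J1}, the starting point is the absence of invariant hypersurfaces.

\subsection{Reduction to polynomial relations}
Let $P\in R$ be irreducible. It involves some $s_j$. Apply Lemma \ref{surf} over the differential field generated by the other $s_i$: it shows that $P$ does not divide $P'$. So the $P$-adic valuation of $E$ satisfies (\ref{mov}) with $v(P')=0$, and its completion is $k((\tau))$ with derivation $d/d\tau$.

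Let $v$ be a divisor of $F$ above $P$. By the theorem of Puiseux, its completion embeds in $k_1((\tau^{1/m}))$ with $k_1$ finite over $k$. Derivations extend uniquely to algebraic extensions, so $v$ is movable. By Lemma \ref{poles}, $s$ has no pole at $v$. By Lemma \ref{formal}, $F\subset k_1((\tau))$, so $v$ is unramified over $P$.

As this holds for every $P$ and every $v$, the elements $x,y,z$ are integral over $R$, and the normalization of $\C^{3n}$ in $F$ is unramified in codimension one. By purity of the branch locus \cite[Exp.~X, 3.1]{SGA}, a finite normal cover of a smooth variety that is unramified in codimension one is \'etale. Since $\C^{3n}$ is simply connected, $F=E$. Hence $x,y,z\in R$.

\subsection{Solution of the polynomial relations}
Give each $x_j$ weight 1, and each $y_j$ and $z_j$ weight 2. The derivation raises weights by at most one. None of $x,y,z$ is constant, because $s$ is dense.

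Eq.~(\ref{xeq}) gives $\wt z\leq2$. Then $xy=z'+bz$ gives $\wt x+\wt y\leq3$. If $\wt x=2$, then $\wt y=1$, and $x(c-z)=y'+y$ forces $z$ to be constant. So $\wt x=1$, that is, $x=\alpha_0+\sum\alpha_jx_j$ with complex $\alpha_j$. By (\ref{xeq}), $x$ divides
\[
x''+\mu x'=\sum_j\alpha_ja_j\left[(a-a_j)(y_j-x_j)-(1-c_j)x_j-x_jz_j\right].
\]
Choose $j\geq1$ with $\alpha_j\neq0$. Since $x$ involves only $x_1,\dots,x_n$, it divides the coefficients of $z_j$ and of $y_j$ separately. The first gives $x=\alpha_jx_j$, and the second gives $a=a_j$. It follows that $y=\alpha_jy_j$ and $z=z_j+c-c_j$. The third equation of (\ref{L}) now reads
\[
x_jy_j+(b-b_j)z_j+b(c-c_j)=\alpha_j^2x_jy_j .
\]
Hence $\alpha_j=\pm1$, $b=b_j$ and $b(c-c_j)=0$. In particular, $s=s_j$ or $s=\sigma s_j$ when $b\neq0$ or $c=c_j$.

\medskip
By induction, a family $\mathbf s$ of such solutions with $x_i\neq\pm x_j$ for $i\neq j$ is algebraically independent over $\C$. Applying Theorem \ref{main} to one solution at a time shows that $d(\mathbf s/M)$ is a multiple of 3 for every differential field $M$. By ($*$), it cannot drop over a field of level 2. This proves our second theorem.

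\begin{theorem}\label{indep}
Let $s_1,\dots,s_n$ be solutions, on a common disc, of Lorenz systems with non-special and possibly different parameters. Suppose that none of them is listed in Proposition \ref{curves}, and that $x_i\neq\pm x_j$ for $i\neq j$. Then the $3n$ functions $x_j,y_j,z_j$ are algebraically independent over $\C(t)$, and more generally over every field of level 2.
\end{theorem}

In the physical range $a>0$, $b>0$, $c>1$, items 3--5 of Proposition \ref{curves} do not occur. Take a non-special triple in this range, for instance $(10,\frac83,28)$, and a nonconstant solution $s$ that does not lie on the $z$-axis. The theorems give the following.
\begin{enumerate}
\item The orbit of $s$ lies on no algebraic surface. This covers every periodic, homoclinic and heteroclinic orbit.
\item The function $x(t)$ satisfies no algebraic differential equation of order at most two with coefficients in a field of level 2. Indeed, $\C(s)=\C(x,x',x'')$.
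\item If $s$ is real and not periodic, then any finitely many distinct real translates $s(t+h_1),\dots,s(t+h_n)$ are algebraically independent. Thus $s$ satisfies no algebraic relation with constant delays.
\end{enumerate}

\section{Conclusion}

We have determined how far reductions of the kind found in \cite{BAB} can go. The general solution of the Lorenz system comes from first-order equations only at $(\frac12,1,0)$, and from second-order equations only in the families (S1)--(S3). In particular, the line $b=1-3a$ contains no new case with $a\neq0$. Outside these families, the only solvable solutions are those of Proposition \ref{curves}. For a fixed triple, all algebraic relations among the other solutions come from the symmetry $\sigma$.

Two questions are not treated here. One is the list of 1-solvable particular solutions at the special triples other than $(\frac12,1,0)$; by Theorem \ref{main}, these lie on invariant algebraic curves or surfaces. The other is the existence of transcendental first integrals.

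\end{document}
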